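\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{rema}{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\en}{\mathsf{e}}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\title{Global extremality and rigidity of elliptical vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish a sharp inequality for planar vorticities with values in $[0,1]$, whose extremals are exactly the elliptical patches. It characterizes Kirchhoff vortices globally among rotating vortices. For the Euler equations around a linear flow, it gives the optimal range in which all simply connected steady patches are ellipses, the nonlinear stability of these ellipses in co-rotating flows, and the following alternative: either the flow carries a steady ellipse, or it destroys every vortex.
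\end{abstract}

\section{Introduction}
We study the motion of a vortex in a planar ideal fluid whose velocity far from the vortex is linear. Writing $z=x+iy$, the vorticity obeys
\begin{equation}\label{euler}
\partial_t\omega+(v+U)\cdot\nabla\omega=0,\qquad v(z)=\frac{i}{2\pi}\int_\CC\frac{\omega(\xi)}{\overline z-\overline\xi}\,dA(\xi),\qquad U(z)=(qy,-px),
\end{equation}
where $p,q$ are real constants. This is the Euler system for the velocity $v+U$, and every linear divergence-free field takes the form of $U$ after a rotation of the axes. The choice $p=q=\Omega$ describes a free vortex seen from a frame turning with angular velocity $\Omega$. The choice $q=-p$ is a pure strain, and $p=0$ is the Couette flow. We shall work in the class
$$
\cA=\Big\{\omega\in L^\infty(\CC)\,;\ 0\le\omega\le1,\ \ \omega\ne0,\ \ \omega\text{ has compact support}\Big\},
$$
the bound $1$ being a choice of time unit. By Yudovich's theory \cite{Y,MB}, which is unaffected by the smooth field $U$, each $\omega_0\in\cA$ generates a unique global solution. It is transported by the area-preserving flow of the log-Lipschitz field $v+U$.

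Let $\cE_r$ be an ellipse centered at the origin, with semi-axes $a$ and $b$ along the $x$ and $y$ axes and $r=a/b$. The patch $\chi_{\cE_r}$ is a steady solution of \eqref{euler} if and only if
\begin{equation}\label{MS}
S(r)\triangleq\frac{r-1}{r+1}-pr+\frac qr=0.
\end{equation}
For $p=q=\Omega$ and $r\neq1$ this is Kirchhoff's law $\Omega=r/(1+r)^2$. The case of a shear is due to Chaplygin, see \cite{MvH}, and the general case to Moore and Saffman \cite{MS}. The unsteady ellipses were described by Kida \cite{Kida}.

Ellipses are not the only steady shapes. Burbea \cite{B} constructed rotating patches, or V-states, near the disc. Hmidi and Mateu \cite{HM} and Castro, C\'ordoba and G\'omez-Serrano \cite{CCG} proved that infinitely many branches bifurcate from the Kirchhoff family, the first one at $r=3$. Burbea's branches were continued globally in \cite{HMW}, and V-states with right-angle corners were recently obtained in \cite{HTZ}. We refer to \cite{G,H2} for recent surveys. On the side of rigidity, the works of Fraenkel \cite{F}, Hmidi \cite{H1} and G\'omez-Serrano, Park, Shi and Yao \cite{GPSY} show that a simply connected V-state with $\Omega\le0$ or $\Omega\ge\frac12$ is a disc. Their conclusion is radial symmetry, which is false as soon as $p\ne q$.

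A related subject is the fate of a vortex in the flow $U$. Equation \eqref{MS} has no root when the strain exceeds about $0.15$, and since \cite{MS} this number has served as a criterion for the destruction of a vortex, although it was computed for ellipses only. The linear stability of the ellipses was studied in \cite{D,MFS}. The nonlinear stability theorems of Wan \cite{W} and Tang \cite{T} for Kirchhoff vortices require the perturbed vorticity to remain in a prescribed bounded region, see also \cite{CJ}. In a co-rotating shear, Nycander \cite{N} proved the existence of energy maximizers, without determining their shape.

Our purpose is to show that the ellipses govern all these questions globally. We begin with Kirchhoff vortices. The energy of $\omega$ is
$$
E(\omega)=-\frac1{4\pi}\iint\log|z-z'|\,\omega(z)\,\omega(z')\,dA(z)\,dA(z').
$$

\begin{Theo}\label{th1}
The following assertions hold.
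\begin{enumerate}
\item Let $\omega\in\cA$ be a free vortex rotating rigidly with angular velocity $\Omega$. Let $r^2\ge1$ be the ratio of its principal moments of inertia. If $r\ge1+\sqrt2$, then
$$
\Omega\le\frac r{(1+r)^2},
$$
with equality if and only if $\omega$ is a Kirchhoff ellipse.
\item Let $r\ge1$, and let $\omega\in\cA$ satisfy $\int\omega=|\cE_r|$ and $\int y^2\omega\le\int_{\cE_r}y^2$. Then $E(\omega)\le E(\chi_{\cE_r})$, with equality only for the horizontal translates of $\chi_{\cE_r}$.
\end{enumerate}
\end{Theo}

To state the second result, let
$$
\Psi(z)=-\frac1{2\pi}\int\log|z-\xi|\,\omega(\xi)\,dA(\xi)+\frac{px^2+qy^2}2,\qquad H(\omega)=E(\omega)+\int\frac{px^2+qy^2}2\,\omega
$$
be the total stream function and the Hamiltonian. We call \emph{steady patch} a nonempty bounded open set $D$ such that, for $\omega=\chi_D$, the function $\Psi$ is constant on the boundary of each connected component of $D$. For a finite union of disjoint $C^1$ Jordan domains, this is the usual condition that $v+U$ be tangent to $\partial D$.

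\begin{Theo}\label{th2}
The following assertions hold.
\begin{enumerate}
\item Assume that $\max(p,q)\le0$ or that $p+q\ge1$. Then every steady patch is, up to a null set, a translate of an ellipse $\cE_r$ with $S(r)=0$.
\item This range is optimal. Each point of its boundary either has a neighborhood in which no steady $\omega\in\cA$ exists, or is a limit of parameters $(p,q)$ admitting a non-elliptical steady Jordan domain.
\item Assume that $\max(p,q)\le0$. Then $S$ has a unique positive root $r$. For every $\omega_0\in\cA$ with $\int\omega_0=|\cE_r|$, the solution of \eqref{euler} satisfies, for all $t\in\mathbb R$,
$$
\inf_{\zeta\in\CC}\|\omega(t)-\chi_{\cE_r+\zeta}\|_{L^1}^2\le C\big(H(\chi_{\cE_r})-H(\omega_0)\big)\le C'\int(1+|z|^2)\,|\omega_0-\chi_{\cE_r}|.
$$
Here $C$ depends only on $(p,q)$, and $C'$ only on $(p,q)$ and $|\cE_r|$.
\end{enumerate}
\end{Theo}

Our last result says that the criterion of Moore and Saffman is exact, for vortices of any shape and any profile.

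\begin{Theo}\label{th3}
For any $(p,q)\in\mathbb R^2$ the following assertions are equivalent.
\begin{enumerate}
\item The function $S$ has no positive root.
\item Equation \eqref{euler} has no steady solution in $\cA$.
\item For every $\omega_0\in\cA$ one has $\|v(t)\|_{L^\infty}\to0$ as $t\to+\infty$.
\end{enumerate}
\end{Theo}

Some comments are in order.

\begin{rema}
For the pure strain $U=\sigma(y,x)$ with $\sigma>0$, and for the Couette flow $U=(qy,0)$, condition (1) reads respectively
$$
\sigma>\frac12\Big(\frac{\sqrt5-1}2\Big)^{5/2}=0.1501\ldots\qquad\text{and}\qquad q>3-2\sqrt2=0.1715\ldots
$$
Theorem \ref{th3} is thus a nonlinear inviscid damping result in the plane, for large data, with the best constant. In contrast with the perturbative theory on the cylinder \cite{BM}, it needs no regularity, but it does use the sign of the vorticity.
\end{rema}

\begin{rema}
On the diagonal $p=q$, Theorem \ref{th2}-(1) is the known rigidity of the disc. Annuli show that some assumption on the holes is needed. Theorem \ref{th2}-(3) covers all aspect ratios and has no confinement hypothesis. It does not apply to the free Kirchhoff ellipse, for which $p=q>0$, and we do not settle the unconditional stability of the latter.
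\end{rema}

\begin{rema}
All the bifurcation points of \cite{HM} lie in the range of Theorem \ref{th1}-(1). Some restriction on $r$ is necessary, since Burbea's three-fold patches have $r=1$ and $\Omega>\frac14$. We do not claim that $1+\sqrt2$ is the best value.
\end{rema}

Let us outline the proof. Everything rests on the inequality
\begin{equation}\label{main}
\int|v|^2\omega\le\frac{M^2}{8\pi}\big(1-|Q|^2\big),\qquad M=\int\omega,\qquad Q=\frac1{M^2}\iint\frac{z-z'}{\overline z-\overline{z'}}\,\omega(z)\,\omega(z'),
\end{equation}
which holds in $\cA$ and is an equality exactly for ellipses. By Melnikov's identity \cite{Mel,MV}, the left-hand side is a multiple of the Menger curvature of $\omega\,dA$. We extend that identity to any number of points, by means of the divided differences of $\overline z$. This produces a sequence of higher curvatures, which is convex for algebraic reasons and bounded because $\omega\le1$. It is therefore nonincreasing, and its first step gives \eqref{main}. The theorems follow by combining \eqref{main} with virial identities.

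We have not found \eqref{main} in the literature, but several ingredients are borrowed. The kernel behind our sequence is the logarithm of the exponential transform \cite{GP}. The passage from \eqref{main} to second moments imitates the free Cram\'er--Rao inequality \cite{V}, and the torsion-type test function of Section \ref{steady} is in the spirit of \cite{GPSY}. The anisotropic interaction $x^2/|z|^2$ appears in the ellipse law of \cite{CMMRSV}. There the ellipses minimize a convex energy, whereas here they solve a nonconvex maximization problem. For the Couette flow we adapt the localized interaction Morawetz estimate of \cite{DM} and the dispersion identity of \cite{IR,P}.

\smallskip
{\bf Notation.} Positive constants are denoted by $C$ or $c$ and may vary. We omit $dA$ from the integrals. In multiple integrals we write $\omega_j=\omega(z_j)$ and $z_{jl}=z_j-z_l=x_{jl}+iy_{jl}$. Finally, $\operatorname{dist}(\omega,D)=\inf_{\zeta}\|\omega-\chi_{D+\zeta}\|_{L^1}$.

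\section{Formulation of the problem}
Recall that $\Psi$ belongs to $C^1\cap W^{2,2}_{\rm loc}$, and that
$$
v+U=(\partial_y\Psi,-\partial_x\Psi),\qquad-\Delta\Psi=\omega-p-q.
$$
If $\omega\in\cA$ has mass $M$, and mass $m$ in the disc of center $z$ and radius $\rho$, then
\begin{equation}\label{vbound}
|v(z)|\le\sqrt{m/\pi}+\frac M{2\pi\rho}\cdot
\end{equation}
Let $(x_c,y_c)$ be the center of mass. We introduce the normalized moments
$$
X=\frac{4\pi}{M^2}\int(x-x_c)^2\omega,\qquad Y=\frac{4\pi}{M^2}\int(y-y_c)^2\omega,\qquad Z=\frac{4\pi}{M^2}\int(x-x_c)(y-y_c)\,\omega,
$$
together with
$$
(\alpha,\beta,\gamma)=\frac1{M^2}\iint\frac{(x_{12}^2,\ y_{12}^2,\ x_{12}y_{12})}{|z_{12}|^2}\,\omega_1\omega_2,\qquad K=\frac{2\pi}{M^2}\int|v|^2\omega.
$$
Thus $\alpha,\beta>0$, $\alpha+\beta=1$ and $Q=\alpha-\beta+2i\gamma$. The antisymmetry of the Biot--Savart kernel gives $\int v\,\omega=0$ and
\begin{equation}\label{sym}
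\frac{4\pi}{M^2}\int\big(xv_2,\ yv_1,\ xv_1,\ yv_2\big)\,\omega=(\alpha,\,-\beta,\,-\gamma,\,\gamma).
\end{equation}
Consequently the center of mass of a solution of \eqref{euler} moves with $U$, and
\begin{equation}\label{virial}
\dot X=2qZ-2\gamma,\qquad\dot Y=-2pZ+2\gamma,\qquad\dot Z=\alpha-\beta-pX+qY.
\end{equation}
The Hamiltonian is conserved, since $\dot H=\int\nabla\Psi\cdot(v+U)\,\omega=0$.

Inside $\cE_r$ the velocity induced by $\chi_{\cE_r}$ is $v=(-ry,x)/(1+r)$, see \cite[Chapter 8]{MB}. Hence, for this patch,
\begin{equation}\label{ell}
X=r,\qquad Y=\frac1r,\qquad\alpha=\frac r{1+r},\qquad Q=\frac{r-1}{r+1},\qquad K=\alpha\beta=\frac{1-Q^2}4\cdot
\end{equation}
Asking $\Psi$ to be constant on $\partial\cE_r$ gives \eqref{MS}. We can now state \eqref{main} precisely.

\begin{Theo}\label{th4}
Every $\omega\in\cA$ satisfies $K\le\frac14(1-|Q|^2)$. Equality holds if and only if $\omega$ is almost everywhere the characteristic function of an ellipse.
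\end{Theo}

It will be used in the following form. Both statements are proved in the next section.

\begin{prop}\label{cor}
Let $\omega\in\cA$.
\begin{enumerate}
\item The three numbers
$$
d_0=\alpha\beta-K,\qquad d_1=K-\frac{\alpha^2}X,\qquad d_2=K-\frac{\beta^2}Y
$$
are nonnegative. If $d_0=0$, then $\omega$ is a translate of some $\chi_{\cE_r}$.
\item We have $XY\ge1$ and
\begin{equation}\label{key}
\frac{1-Y}{1+Y}\le\alpha-\beta\le\frac{X-1}{X+1}\cdot
\end{equation}
Equality on either side of \eqref{key} forces $d_0=0$.
\end{enumerate}
\end{prop}

\section{Proof of the main inequality}
Set $d\mu=\omega\,dA/\pi$ and $m=M/\pi$. We denote by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ the norm and the scalar product of $L^2(\mu^n)$. The Cauchy transform
$$
\mathcal C(z)=\int\frac{d\mu(\xi)}{z-\xi}
$$
satisfies $v=\frac i2\overline{\mathcal C}$, so that $K=\|\mathcal C\|^2/(2m^2)$.

To distinct points $z_1,\dots,z_n$ we attach the weights $\lambda_j=\prod_{l\ne j}z_{jl}^{-1}$. Summing the residues of $1/\prod_l(z-z_l)$ and of $z/\prod_l(z-z_l)$, we find
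\begin{equation}\label{res}
\sum_j\lambda_j=0\quad(n\ge2),\qquad\qquad\sum_jz_j\lambda_j=0\quad(n\ge3).
\end{equation}
The divided differences of $\overline z$ and of $\mathcal C$ are
$$
A_n(z_1,\dots,z_n)=\sum_j\overline{z_j}\,\lambda_j,\qquad B_n(z_1,\dots,z_n)=-\int\frac{d\mu(\xi)}{\prod_j(\xi-z_j)}\cdot
$$
In particular
$$
B_1=\mathcal C,\qquad A_2=\frac{\overline{z_{12}}}{z_{12}},\qquad B_2=\frac{\mathcal C(z_1)-\mathcal C(z_2)}{z_{12}}\cdot
$$
For $j\ne l$ and $k\ge1$ we put
$$
T_{jl}=-|z_{jl}|^2\lambda_j\overline{\lambda_l}=\prod_{s\ne j,l}\frac1{z_{js}\,\overline{z_{ls}}},\qquad c_k=\frac1{k!}\int T_{12}\,d\mu^{k+2}.
$$

\begin{prop}\label{seq}
The following assertions hold.
\begin{enumerate}
\item The integrals defining $c_k$ converge absolutely, and the sequence $(c_k)$ is bounded.
\item For every $k\ge1$,
$$
\frac{\|B_k\|^2}{k!}=\frac{\langle A_{k+1},B_{k+1}\rangle}{(k+1)!}=\frac{\|A_{k+2}\|^2}{(k+2)!}=c_k.
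$$
\item The sequence $(c_k)$ is nonincreasing.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf(1)} Let $d$ be the diameter of the support of $\mu$. Let $z_1\neq z_2$ lie in this support and put $\delta=|z_{12}|$. We estimate
$$
\Lambda(z_1,z_2)=\int\frac{d\mu(z)}{|z-z_1|\,|z-z_2|}
$$
using $d\mu\le dA/\pi$. By scaling, the disc $|z-z_1|\le2\delta$ contributes at most an absolute constant $C_0$. Outside this disc we have $|z-z_2|\ge|z-z_1|-\delta$. Therefore
$$
\Lambda(z_1,z_2)\le C_0+\int_{2\delta}^{d+\delta}\frac{2\,d\rho}{\rho-\delta}=2\log\frac R\delta,\qquad R=d\,e^{C_0/2}.
$$
It follows that
$$
\int|T_{12}|\,d\mu^{k+2}=\iint\Lambda^k\,d\mu^2\le m\int_0^R\Big(2\log\frac R\rho\Big)^k2\rho\,d\rho=m\,R^2\,k!\,.
$$

{\bf(2)} Take $n=k+2$. By (1) and the symmetry of $\mu^n$, each $T_{jl}$ is integrable and has integral $k!\,c_k$.

$\bullet$ {\it Computation of $\|B_k\|^2$.} By definition,
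$$
|B_k(z_3,\dots,z_n)|^2=\iint T_{12}\,d\mu(z_1)\,d\mu(z_2),
$$
and hence $\|B_k\|^2=k!\,c_k$.

$\bullet$ {\it Computation of $\langle A_{k+1},B_{k+1}\rangle$.} The weights of $z_1,\dots,z_{n-1}$ are the numbers $z_{jn}\lambda_j$, and their sum is zero. Thus, at $(z_1,\dots,z_{n-1})$,
$$
A_{n-1}=\sum_{j<n}|z_{jn}|^2\lambda_j,\qquad B_{n-1}=-\int\lambda_n\,d\mu(z_n),\qquad A_{n-1}\overline{B_{n-1}}=\sum_{j<n}\int T_{jn}\,d\mu(z_n).
$$
The last sum has $k+1$ terms, so its integral is $(k+1)!\,c_k$.

$\bullet$ {\it Computation of $\|A_{k+2}\|^2$.} We expand $|z_{jl}|^2=|z_j|^2+|z_l|^2-z_j\overline{z_l}-\overline{z_j}z_l$ and use \eqref{res}. This gives
$$
\sum_{j\ne l}T_{jl}=\Big|\sum_jz_j\lambda_j\Big|^2+\Big|\sum_j\overline{z_j}\lambda_j\Big|^2=|A_n|^2,
$$
which for $n=3$ is Melnikov's identity. The sum has $(k+2)(k+1)$ terms, so its integral is $(k+2)!\,c_k$.

{\bf(3)} According to (2), the $c_k$ are real and, for $k\ge2$,
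$$
c_{k-1}-2c_k+c_{k+1}=\frac{\|A_{k+1}-B_{k+1}\|^2}{(k+1)!}\ge0.
$$
A bounded convex sequence is nonincreasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
For $n=3$ the weights are integrable, have the same integral and add up to zero. Hence
\begin{equation}\label{zero}
\int\mathcal C^2\,d\mu=\int\lambda_1\,d\mu^3=0,\qquad\langle B_2,1\rangle=-\int\lambda_3\,d\mu^3=0.
\end{equation}
Moreover $\|A_2\|^2=m^2$ and $\langle A_2,1\rangle=m^2\overline Q$. Using Proposition \ref{seq} we obtain
$$
0\le\|A_2-\overline Q-B_2\|^2=m^2(1-|Q|^2)-4c_1+2c_2\le m^2(1-|Q|^2)-2c_1.
$$
Since $c_1=\|\mathcal C\|^2=2m^2K$, this is the desired inequality. Ellipses give equality by \eqref{ell}.

Conversely, assume equality. After a translation and a rotation, the center of mass is the origin and $Q=\alpha-\beta$ is real. We have $B_2=A_2-Q$ almost everywhere for $\mu^2$, so $\mathcal C(z)-\overline z+Qz$ is constant $\mu$-almost everywhere. The constant vanishes because $\int\mathcal C\,d\mu=0$. Thus $v=(-\alpha y,\beta x)$ $\mu$-almost everywhere, and \eqref{sym} yields $X=r$ and $Y=1/r$, where $r=\alpha/\beta$. Let $\cE_r$ have area $M$ and semi-axes $a,b$. By \eqref{ell},
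$$
\int\Big(\frac{x^2}{a^2}+\frac{y^2}{b^2}-1\Big)\big(\omega-\chi_{\cE_r}\big)=0.
$$
The integrand is nonnegative since $0\le\omega\le1$. We conclude that $\omega=\chi_{\cE_r}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cor}]
{\bf(1)} Theorem \ref{th4} reads $K\le\alpha\beta-\gamma^2$. So $d_0\ge0$, and $d_0=0$ only for an ellipse with $\gamma=0$, whose axes are then parallel to the coordinate axes. Next, the real part of the first identity in \eqref{zero} gives
$$
\frac{4\pi}{M^2}\int v_1^2\,\omega=\frac{4\pi}{M^2}\int v_2^2\,\omega=K.
$$
Take the center of mass as origin. The Cauchy--Schwarz inequality in \eqref{sym} yields $\alpha^2\le XK$ and $\beta^2\le YK$.

{\bf(2)} By definition,
\begin{equation}\label{dd}
\beta-\frac\alpha X=\frac{d_0+d_1}\alpha,\qquad\alpha-\frac\beta Y=\frac{d_0+d_2}\beta\cdot
\end{equation}
Hence $\alpha\le X\beta$ and $\beta\le Y\alpha$, and equality in either one forces $d_0=0$. As $\alpha+\beta=1$, these two inequalities are equivalent to \eqref{key}. Their product gives $XY\ge1$.
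\end{proof}

\section{Study of the steady states}\label{steady}

\begin{proof}[Proof of Theorem \ref{th1}-(1)]
The vortex is a steady solution of \eqref{euler} with $p=q=\Omega$. Choose the principal axes, so that $X=r^2Y$. Since $XY\ge1$, we have $X\ge r$. From $\dot Z=0$ in \eqref{virial} and from \eqref{key} we get
$$
\Omega\Big(1-\frac1{r^2}\Big)=\frac{\alpha-\beta}X\le\frac{X-1}{X(X+1)}\le\frac{r-1}{r(r+1)}\cdot
$$
The last step holds because $s\mapsto\frac{s-1}{s(s+1)}$ decreases on $[1+\sqrt2,\infty)$. This is the announced bound. Equality implies equality in \eqref{key}, so that $\omega$ is an ellipse. The converse is Kirchhoff's law.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}-(1)]
On each component of $D$, let $G$ be equal to $\Psi$ minus its boundary value, and let $G=0$ outside $D$. Then $G$ is Lipschitz and compactly supported, and $\nabla G=\chi_D\nabla\Psi$ almost everywhere. From $\int\nabla G=0$ and $\int_Dv=0$ we get $px_c=qy_c=0$. We may therefore move the center of mass to the origin without changing $U$.

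Set $W=\frac{4\pi}{M^2}\int G$. Integrating by parts,
\begin{equation}\label{ibp}
\int_Dx\,\partial_x\Psi=\int_Dy\,\partial_y\Psi=-\int G,\qquad\int_D|\nabla\Psi|^2=(1-p-q)\int G.
\end{equation}
Since $\nabla\Psi=(px-v_2,\,qy+v_1)$, formula \eqref{sym} turns these identities into
$$
W=\alpha-pX=\beta-qY,\qquad2K-2p\alpha-2q\beta+p^2X+q^2Y=(1-p-q)W.
$$
Inserting the first two into the third gives $2K=W+p\alpha+q\beta$. We now substitute $p=(\alpha-W)/X$ and $q=(\beta-W)/Y$, and find
$$
d_1+d_2=W\Big(1-\frac\alpha X-\frac\beta Y\Big).
$$
In view of \eqref{dd}, this becomes
\begin{equation}\label{rig}
d_1+d_2=\frac W\alpha\,(d_0+d_1)+\frac W\beta\,(d_0+d_2).
\end{equation}
We claim that $d_0=0$.

$\bullet$ {\it Case $\max(p,q)\le0$.} Here $W\ge\alpha$ and $W\ge\beta$. The right-hand side of \eqref{rig} is then at least $2d_0+d_1+d_2$, and the claim follows.

$\bullet$ {\it Case $p+q>1$.} Since $\Delta\Psi\ne0$ in $D$, the last identity in \eqref{ibp} gives $W<0$. The two sides of \eqref{rig} have opposite signs, so both vanish and $d_0=0$.

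$\bullet$ {\it Case $p+q=1$.} By \eqref{ibp} we have $\nabla\Psi=0$ in $D$, hence $W=0$ and $d_1=d_2=0$. Thus $K=\alpha^2/X=p\alpha$, and likewise $K=q\beta$. It follows that $1=K/\alpha+K/\beta=K/(\alpha\beta)$.

By Proposition \ref{cor}, $D$ is an ellipse $\cE_r$ up to a null set. The relation $\alpha-pX=\beta-qY$ is then $S(r)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}-(2)]
We shall bifurcate from the steady ellipses, using the computations of \cite{HM}. Fix $Q\in(0,1)$ and $\delta\in(0,1)$, and put $r=\frac{1+Q}{1-Q}$. The ellipse $\cE_r$ is steady for all the parameters
\begin{equation}\label{line}
p=\frac1{1+r}-\frac\nu r,\qquad q=\frac r{1+r}-\nu r,\qquad\nu\in\mathbb R.
\end{equation}
Kirchhoff's case $p=q$ corresponds to $\nu_0=(1-Q^2)/4$. Consider the spaces, with real coefficients,
$$
\mathcal X=\Big\{h=\sum_{n\ge2}a_nw^n\in C^{1+\delta}(\T)\Big\},\qquad\mathcal Y=\Big\{\sum_{n\ge1}g_n\Ima w^n\in C^\delta(\T)\Big\}.
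$$
For small $h\in\mathcal X$ and $w=e^{i\theta}$, let $\Phi(w)=w+Q\overline w+h(w)$. Define $F(\nu,h)=-2\,\partial_\theta(\Psi\circ\Phi)$, where $\Psi$ is associated with \eqref{line} and with the domain enclosed by $\Phi(\T)$. The zeros of $F$ are steady patches. It is convenient to use the variable
$$
k=(\overline w-Qw)\,h=\sum_{n\ge1}k_nw^n.
$$
The map $h\mapsto k$ is an isomorphism onto the space of such series in $C^{1+\delta}(\T)$ with real coefficients.

Propositions 1 and 2 of \cite{HM} state that $F(\nu_0,\cdot)$ is of class $C^1$ from a neighborhood of $0$ in $\mathcal X$ to $\mathcal Y$, and that the following formula holds for $\nu=\nu_0$ (the overall sign is the one obtained in the proof given there):
\begin{equation}\label{lin}
\partial_hF(\nu,0)h=-\sum_{n\ge1}(2\nu n-1-Q^n)\,k_n\Ima w^n.
\end{equation}
With $P=x^2/r+ry^2-(1-Q^2)$ we have
$$
F(\nu,h)=F(\nu_0,h)+(\nu-\nu_0)\,\partial_\theta(P\circ\Phi),\qquad P\circ\Phi=2\Rea k+O(\|h\|^2).
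$$
So $F$ is $C^1$, $\partial_\nu\partial_hF$ is continuous, and \eqref{lin} holds for every $\nu$.

For $\nu\ne0$ the operator \eqref{lin} is a compact perturbation of $k\mapsto-2\nu\Ima(wk')$, which is invertible because the Hilbert transform is bounded on $C^\delta$. Hence it is Fredholm of index zero. The numbers $\nu_n=(1+Q^n)/(2n)$ are strictly decreasing. Fix $n\ge3$. At $\nu=\nu_n$ the kernel is spanned by $k=w^n$ and the range is $\{g_n=0\}$. The $\nu$-derivative of \eqref{lin} sends $w^n$ to $-2n\Ima w^n$, which is not in the range. The Crandall--Rabinowitz theorem \cite{CR} thus provides zeros of $F$ with $\nu\to\nu_n$ and $k=\varepsilon w^n+o(\varepsilon)$ as $\varepsilon\to0$.

These curves are not ellipses for small $\varepsilon\ne0$. Otherwise, along a sequence, they would have equations $P=R_\varepsilon$, where $R_\varepsilon$ is a quadratic polynomial without constant term. Such a polynomial is determined by its restriction to $\{P=0\}$. From $R_\varepsilon\circ\Phi=2\varepsilon\cos n\theta+o(\varepsilon)$ we would get $R_\varepsilon=O(\varepsilon)$, and $\cos n\theta$ would be a trigonometric polynomial of degree at most two.

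It remains to locate the points \eqref{line} with $\nu=\nu_n$. For fixed $r$ and $n\to\infty$, they tend to $(\frac1{1+r},\frac r{1+r})$. For $r=sn$ with $s>0$ fixed, they tend to $\big(0,\,1-\frac s2(1+e^{-2/s})\big)$, and the second coordinate covers $(-\infty,1)$ as $s$ varies. A quarter turn exchanges $p$ and $q$. Hence the bifurcation points accumulate at every point of the boundary of the quadrant $\{p,q\le0\}$ and of the segment $\{p+q=1,\ p,q\ge0\}$.

Near any other point of the line $p+q=1$ we may assume $p<0$ and $q>1$. Then $S(r)>\frac{r-1}{r+1}+\frac1r>0$ for all $r>0$. No steady solution exists there, by Theorem \ref{th3}, whose proof is independent of the present one.
\end{proof}

\section{Study of the energy}
In this section all ellipses have area $M$, and $B=\cE_1$ is the disc, of radius $\rho$. Set
$$
\en(\omega)=\frac{8\pi}{M^2}\big(E(\omega)-E(\chi_B)\big),\qquad g(r)=\log\frac{4r}{(1+r)^2},\qquad N_s(\omega)=\iint_{|z_{12}|<s}\omega_1\omega_2.
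$$
The Riesz rearrangement inequality gives $N_s(\omega)\le N_s(\chi_B)$ for all $s>0$ and all $\omega\in\cA$ of mass $M$. We shall use its quantitative form, due to Christ and extended to densities by Frank and Lieb \cite{FL}: for an absolute constant $c>0$,
$$
N_s(\chi_B)-N_s(\omega)\ge c\operatorname{dist}(\omega,B)^2\qquad\text{when}\quad\tfrac12\rho\le s\le\tfrac32\rho.
$$
Since $E(\chi_B)-E(\omega)=\frac1{4\pi}\int_0^\infty\big(N_s(\chi_B)-N_s(\omega)\big)\frac{ds}s$, it follows that
\begin{equation}\label{riesz}
\en(\omega)\le-c\,M^{-2}\operatorname{dist}(\omega,B)^2.
\end{equation}
The inequality \eqref{key} allows us to carry \eqref{riesz} from the disc to every ellipse.

\begin{prop}\label{energy}
We have $\en(\chi_{\cE_r})=g(r)$. Given $\omega\in\cA$, define $\ell=X$ if $X<1$, $\ell=1/Y$ if $Y<1$, and $\ell=1$ otherwise. Then $X\ge\ell$, $Y\ge1/\ell$ and
$$
\en(\omega)\le g(\ell)-c\,M^{-2}\operatorname{dist}(\omega,\cE_\ell)^2.
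$$
\end{prop}

\begin{proof}
As $XY\ge1$, the number $\ell$ is well defined and satisfies the first two inequalities. For $s>0$, let $\omega^s(x,y)=\omega(x/\sqrt s,\,y\sqrt s)$. This function belongs to $\cA$, has mass $M$, and its moments are $sX$ and $Y/s$. Changing variables in the energy and differentiating, we get
$$
s\frac d{ds}\,\en(\omega^s)=-(\alpha-\beta)(\omega^s),\qquad\text{whereas}\qquad s\,g'(s)=-\frac{s-1}{s+1}\cdot
$$
Taking $\omega=\chi_B$ and using \eqref{ell} gives $\en(\chi_{\cE_r})=g(r)$.

In general, \eqref{key} shows that $s\mapsto\en(\omega^s)-g(sX)$ is nondecreasing and that $s\mapsto\en(\omega^s)-g(Y/s)$ is nonincreasing. We compare the values at $s=1$ and $s=1/\ell$, using the first function if $X<1$ and the second if $Y<1$. Since $g(1)=0$ and $g(1/\ell)=g(\ell)$, we obtain in all cases
$$
\en(\omega)\le g(\ell)+\en(\omega^{1/\ell}).
$$
It suffices now to apply \eqref{riesz} and to note that $\operatorname{dist}(\omega^{1/\ell},B)=\operatorname{dist}(\omega,\cE_\ell)$.
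\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}-(2)]
The assumptions give $Y\le1/r$, hence $\ell\ge r\geq1$. The function $g$ is strictly decreasing on $[1,\infty)$, so Proposition \ref{energy} yields $\en(\omega)\le g(r)$. Equality forces $\ell=r$ and $\omega$ to be a translate of $\chi_{\cE_r}$. The translation is horizontal by the assumption on $\int y^2\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}-(3)]
For $p,q\le0$ the function $S$ has a positive derivative, is negative near $0$ and is positive near infinity. Let $r$ be its root. The function $j(s)=g(s)+ps+q/s$ satisfies $s\,j'(s)=-S(s)$. Therefore
$$
j(r)-j(\ell)\ge c\min\big(1,|\log(\ell/r)|\big)^2\ge c\,M^{-2}\,\|\chi_{\cE_\ell}-\chi_{\cE_r}\|_{L^1}^2 .
$$
Let $\omega\in\cA$ have mass $M$. Using $p,q\le0$ and Proposition \ref{energy}, we find
\begin{align*}
\frac{8\pi}{M^2}\big(H(\chi_{\cE_r})-H(\omega)\big)&\ge j(r)-\en(\omega)-pX-qY\\
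&\ge j(r)-j(\ell)+c\,M^{-2}\operatorname{dist}(\omega,\cE_\ell)^2\ \ge\ c\,M^{-2}\operatorname{dist}(\omega,\cE_r)^2.
\end{align*}
We apply this to $\omega(t)$ and use the conservation of $H$. This gives the first inequality.

For the second one, put $f=\omega_0-\chi_{\cE_r}$ and let $\Psi$ be the stream function of the ellipse. As $f$ has zero mean, $E(f)\ge0$, and thus
$$
H(\chi_{\cE_r})-H(\omega_0)=-\int\Psi f-E(f)\le C\int(1+|z|^2)\,|f|.\qedhere
$$
\end{proof}

\section{Destruction of the vortices}
This section contains the proof of Theorem \ref{th3}. The implication $(3)\Rightarrow(2)$ is clear, and $(2)\Rightarrow(1)$ follows from \eqref{MS}.

Assume now that $S$ has no positive root. If $p,q\le0$ or if $p,q>0$, then $S$ changes sign. After a quarter turn we may thus suppose $p\le0<q$. In that case $S$ tends to $+\infty$ at $0$, and to $1$ or $+\infty$ at infinity, so $\kappa=\inf S$ is positive. By Proposition \ref{cor}, every element of $\cA$ satisfies
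\begin{equation}\label{coer}
\alpha-\beta-pX+qY\ge\frac{1-Y}{1+Y}-\frac pY+qY=S(1/Y)\ge\kappa.
\end{equation}
This bounds $\dot Z$ from below. However, a thin filament is enough to make $Z$ grow, and we have to localize \eqref{coer} to exclude a surviving core. Set
$$
\Pi(t,\rho)=\frac1{M^2}\iint_{|z_{12}|\le\rho}\omega_1\omega_2.
$$
Any disc of radius $\rho/2$ carries a mass at most $M\sqrt{\Pi(t,\rho)}$. In view of \eqref{vbound}, the proof will be complete once we establish the following result.

\begin{prop}
Assume that $p\le0<q$ and $\kappa>0$, and let $\omega_0\in\cA$. Then $\Pi(t,\rho)\to0$ as $t\to+\infty$, for every $\rho>0$.
\end{prop}

\begin{proof}
{\bf(1)} {\it The hyperbolic case $p<0$.} Let $\varphi_t$ be the flow, $\sigma=\sqrt{|p|q}$, and $u_\pm=\sqrt{|p|}\,x\pm\sqrt q\,y$. The velocity $v$ is bounded uniformly in time. Hence the differences of $u_\pm$ between two particles satisfy
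$$
\Big|\frac d{dt}\,\delta u_\pm\mp\sigma\,\delta u_\pm\Big|\le b
$$
for some constant $b$. For particles starting in the support of $\omega_0$, the quantity $\delta u_-$ is uniformly bounded for $t\geq0$. Moreover, either $|\delta u_+|\le b/\sigma$ for all $t\ge0$, or $|\delta u_+|\to\infty$. So ``staying at bounded distance'' is an equivalence relation on the support of $\omega_0$. Its classes are closed, and their images under $\varphi_t$ have uniformly bounded diameter.

Suppose that a class $\Gamma$ has positive mass, and let $f(t)=(\omega_0\chi_\Gamma)\circ\varphi_t^{-1}\in\cA$. This function is transported by the sum of $U$, its own velocity, and the velocity $\widetilde v$ induced by $\omega-f$. Each particle outside $\Gamma$ moves infinitely far from $\varphi_t(\Gamma)$. By dominated convergence, the mass of $\omega-f$ within any fixed distance of $\varphi_t(\Gamma)$ tends to zero. Then \eqref{vbound} shows that $\widetilde v\to0$ uniformly on $\varphi_t(\Gamma)$. The computation leading to \eqref{virial}, applied to $f$ and combined with \eqref{coer}, gives
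$$
\frac d{dt}Z(f(t))\ge\kappa-o(1).
$$
This is impossible, since $Z(f(t))$ is bounded. All classes therefore have zero mass, and almost every pair of particles separates. The conclusion follows by dominated convergence.

\smallskip
{\bf(2)} {\it The Couette case $p=0$.} The constants may now depend on $\omega_0$ and $q$. Since $y_c$ is constant, the conservation of $H$ reads
\begin{equation}\label{cons}
qY(t)=\frac1{M^2}\iint\log|z_{12}|^2\,\omega_1\omega_2+\text{const}.
\end{equation}
By \eqref{virial}, $X$ and $Y$ grow at most polynomially. Jensen's inequality in \eqref{cons} then bounds $Y$ by a logarithm, and a second use of \eqref{virial} gives
\begin{equation}\label{apriori}
Y(t)\le C\log(2+t),\qquad X(t)\le C(1+t)^2\log(2+t).
\end{equation}

$\bullet$ {\it Localization of \eqref{coer}.} For $f\in\cA$, multiplying \eqref{coer} by the cube of the mass yields
$$
\iiint\frac{x_{12}^2-y_{12}^2}{|z_{12}|^2}\,f_1f_2f_3+2\pi q\iint y_{12}^2\,f_1f_2\ge\kappa\iiint f_1f_2f_3.
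$$
Fix $R>0$. We take $f=\omega\,\chi_{\{s<x<s+R\}}$ and integrate with respect to $ds/R$. With
$$
\eta(s)=\Big(1-\frac{|s|}R\Big)_+,\qquad\eta_*=\eta\big(\max(|x_{12}|,|x_{13}|,|x_{23}|)\big),
$$
we obtain
\begin{equation}\label{loc}
\iiint\eta_*\,\frac{x_{12}^2-y_{12}^2}{|z_{12}|^2}\,\omega_1\omega_2\omega_3+2\pi q\iint\eta(x_{12})\,y_{12}^2\,\omega_1\omega_2\ge\kappa\iiint\eta_*\,\omega_1\omega_2\omega_3.
\end{equation}

$\bullet$ {\it Morawetz estimate.} Let $\vartheta$ be the odd primitive of $\eta$, and put
$$
I(t)=\iint\vartheta(x_{12})\,y_{12}\,\omega_1\omega_2,\qquad\text{so that}\qquad|I|\le CR\sqrt Y.
$$
We differentiate along the flow and symmetrize the Biot--Savart kernel. This gives
$$
2\pi\dot I=2\pi q\iint\eta(x_{12})\,y_{12}^2\,\omega_1\omega_2+\iiint J\,\omega_1\omega_2\omega_3,
$$
where
$$
J=\frac{\big(\vartheta(x_{13})-\vartheta(x_{23})\big)x_{12}-\big(\eta(x_{13})y_{13}-\eta(x_{23})y_{23}\big)y_{12}}{|z_{12}|^2}\cdot
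$$
Between $x_{23}$ and $x_{13}$ we have $\eta\ge\eta_*$, so the first product in the numerator is at least $\eta_*x_{12}^2$. For the second one we write
$$
\eta(x_{13})y_{13}-\eta(x_{23})y_{23}=\eta_*y_{12}+\big(\eta(x_{13})-\eta_*\big)y_{12}+\big(\eta(x_{13})-\eta(x_{23})\big)y_{23}.
$$
Both differences in parentheses are at most $|x_{12}|/R$ in absolute value. Consequently
$$
J\ge\eta_*\,\frac{x_{12}^2-y_{12}^2}{|z_{12}|^2}-\frac{|y_{12}|+|y_{23}|}{2R},
$$
and \eqref{loc} implies
$$
2\pi\dot I\ge\kappa\iiint\eta_*\,\omega_1\omega_2\omega_3-\frac{C\sqrt Y}R\cdot
$$
For $T\ge2$ we choose $R=\sqrt T$ and integrate. By \eqref{apriori},
\begin{equation}\label{mor}
\int_0^T\iiint\eta_*\,\omega_1\omega_2\omega_3\,dt\le C\sqrt{T\log T}.
\end{equation}

$\bullet$ {\it Decay of $\beta$ on average.} If $|x_{12}|$ and $|x_{13}|$ are at most $R/4$, then $\eta_*\ge\frac12$. Using the Cauchy--Schwarz inequality in the variable $z_1$, we get
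$$
\beta\le\frac1{M^2}\iint_{|x_{12}|\le R/4}\omega_1\omega_2+\frac{CY}{R^2}\le C\Big(\iiint\eta_*\,\omega_1\omega_2\omega_3\Big)^{\frac12}+\frac{CY}{R^2}\cdot
$$
Together with \eqref{mor} this gives $\int_0^T\beta\,dt\le CT^{3/4}(\log T)^{1/4}$. Summing over dyadic intervals,
\begin{equation}\label{beta}
\int_1^\infty\frac{\beta(t)}t\,dt<\infty.
\end{equation}

$\bullet$ {\it Decay for all times.} The quantity $V=X-2qtZ+q^2t^2Y$ is a multiple of the variance of $x-qty$, hence nonnegative. By \eqref{virial},
$$
\dot V=-2\gamma-2qt(1-2\beta)+q^2t^2\dot Y,
$$
that is,
$$
q^2\dot Y=\frac d{dt}\Big(\frac V{t^2}\Big)+\frac{2V}{t^3}+\frac{2q(1-2\beta)}t+\frac{2\gamma}{t^2}\cdot
$$
We integrate from $1$ to $t$, and use $V\ge0$, $|\gamma|\le\frac12$ and \eqref{beta}. The result is
$$
qY(t)\ge2\log t-C.
$$
On the other hand, set $L=t^2\log t$ for large $t$. For every $z\neq0$,
$$
\log|z|^2\le\log L+\frac{|z|^2}L-\chi_{\{|z|\le\rho\}}\log\frac L{\rho^2}\cdot
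$$
Inserting this in \eqref{cons} and using \eqref{apriori}, we obtain
$$
qY(t)\le\log L+C-\Pi(t,\rho)\log\frac L{\rho^2}\cdot
$$
The two bounds on $Y$ give $\Pi(t,\rho)\log(L/\rho^2)\le\log\log t+C$. Hence $\Pi(t,\rho)\to0$, which ends the proof of the proposition and of Theorem \ref{th3}.
\end{proof}

\end{document}
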